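# The Tate conjecture beyond geometric genus one: lifting in higher codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Kuga–Satake approach to the Tate conjecture for divisors to families with arbitrary $h^{2,0}$. The transcendental cohomology must be of orthogonal or unitary Shimura type, and each simple summand must have at least as many moduli as holomorphic two-forms. As an application, we prove the conjecture in large characteristic for every smooth member of a four-dimensional family of quintic surfaces. This gives the Birch–Swinnerton-Dyer conjecture for a family of elliptic curves of height three.

## 1. Introduction

### 1.1. Statements of main results

The purpose of this paper is to remove the restriction $h^{2,0}=1$ from the Kuga–Satake method in positive characteristic. For K3 surfaces, the Tate conjecture was established in a long series of works, including [ASD, NO, Ma, Ch, MP]. Moonen [Mo] treated varieties with $h^{2,0}=1$ and non-constant periods in characteristic $0$. Hamacher–Yang–Zhao [HYZ] treated their reductions, and Guo–Yang [GY] included surfaces whose natural models are singular.

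In the lifting arguments of [MP, HYZ, GY], deforming a class imposes one equation. We deal with classes that impose several. For a concrete case, put $u=x_1^2x_3+x_2x_4^2$ and $v=x_1x_2^2+x_3^2x_4$, and consider
$$P=a_1(x_1^5+x_4^5)+a_2(x_2^5+x_3^5)+x_1x_4(a_3u+a_4v)+x_2x_3(a_5u+a_6v).\tag{1.1}$$
These quintics are invariant under the dihedral group $D_5$ generated by $\mu:x_i\mapsto\zeta_5^ix_i$ and $\iota:x_i\mapsto x_{5-i}$. The smooth ones have $p_g=4$ and four moduli. Write
$$P(tw+y,\,w+z,\,w-z,\,tw-y)=w\bigl(P_0w^4+P_2w^2+P_4\bigr),\tag{1.2}$$
where $P_j$ is a form of degree $j$ in $y,z$ whose coefficients are polynomials in $t$.

**Theorem 1.1.** *Let $p$ be sufficiently large, and suppose that (1.1) defines a smooth surface over a finite field $k$ of characteristic $p$. Then the Jacobian of $Y^2=P_2^2-4P_0P_4$ is an elliptic curve of height $3$ over $k(t)$, and it satisfies the BSD conjecture.*

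Over $k(t)$, height $2$ is the K3 case, treated in [ASD]. Theorem 1.1 comes from the following result.

**Theorem 1.2.** *Let $p$ be sufficiently large. Every smooth quintic (1.1) over a finitely generated field of characteristic $p$ satisfies the Tate conjecture.*

There is no condition on the Newton polygon or the number of Tate classes. A pencil of quintics with more symmetry was treated by Rams–Schütt [RS] through its Godeaux and K3 quotients.

Here is the orthogonal case of our general theorem. Theorem 4.1 also covers unitary groups of higher signature.

**Theorem 1.3.** *Let $B\subset\mathbb C$ be a finitely generated ring, $S$ a smooth quasi-projective $B$-scheme with $S_{\mathbb C}$ connected, and $\mathcal X\to S$ a smooth projective family. Suppose that every simple summand $T$ of the transcendental part of $H^2$ of a very general complex fiber satisfies the following conditions.*

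1. *$F=\operatorname{End}_{\rm Hdg}(T)$ is a totally real field, $\dim_FT\ge5$, and every eigenspace of $F$ on $T^{2,0}$ has dimension at most one.*
2. *The period map of $T$ has generic rank at least $h^{2,0}(T)$.*

*Then there is a dense open subscheme $S^\circ\subset S$ such that the Tate conjecture for divisors holds for the fiber over every point of $S^\circ$ of positive characteristic.*

The Noether–Lefschetz loci of such a family are dense, so passing to $S^\circ$ does not remove the fibers with extra Tate classes.

**Remark 1.4** (Limitations). We do not prove the Tate conjecture for arbitrary surfaces. The periods must lie in a Shimura variety, which is not so for a general quintic. Condition 2 says that Noether–Lefschetz loci have nonnegative expected dimension, and our lifting argument needs it. We also do not compute the excluded primes.

### 1.2. Ideas of proof

**The lifting method.** As in [MP], we express Tate classes through special endomorphisms of an abelian variety, here using Kisin's version of Tate's theorem. We then lift each special endomorphism to characteristic $0$ *along $S$* and apply the Lefschetz $(1,1)$-theorem.

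The deformation locus is cut out by $h=h^{2,0}(T)$ equations. If it has no point of characteristic $0$, it has codimension less than $h$ in the special fiber. For $h=1$ it must then fill the special fiber, which [HYZ] excludes by monodromy. For $h>1$ it could be an uncontrolled proper subvariety, depending on $p$ and on the class.

**Transcendence.** Such a subvariety carries horizontal sections that stay in the Hodge filtration. Over $\mathbb C$, the Ax–Schanuel theorem bounds the dimension of this kind of locus for all complex horizontal sections. The bound is detected by jets of one fixed order, so it persists modulo large primes.

**Frobenius.** The argument needs a nonzero section for each embedding of $F$. If $p$ does not split in $F$, some components of a primitive class may vanish modulo $p$. We divide each component by its own power of $p$. The resulting sections lie in different steps of the Hodge filtration, but the indices of these steps sum to zero. This turns out to preserve the codimension bound.

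**Remark 1.5** (Earlier techniques). The passage from Ax–Schanuel to large characteristic through jets is due to Urbanik [Ur], and Urbanik–Yang [UY] apply it to supersingular loci. Proposition 2.7 is modeled on Hazewinkel's functional equation lemma. The resulting count of equations also appears in Madapusi's theory of derived special cycles.

### 1.3. Notations and conventions

Fix a prime $\ell$, inverted on all bases. A *Tate class* is an $\ell$-adic class fixed by an open subgroup of the Galois group. We prove the Tate conjecture in the form that the Tate classes in $H^2(X_{\bar k},\mathbb Q_\ell(1))$ are spanned by divisors. This is unaffected by finitely generated extensions of $k$.

Throughout, $B$ and $f:\mathcal X\to S$ are as in the first sentence of Theorem 1.3, and $n=\dim S_{\mathbb C}$. To *enlarge* $B$ is to replace it by a larger finitely generated subring of $\mathbb C$. For $k$ algebraically closed of characteristic $p$, write $W=W(k)$ and $K=W[1/p]$. Variations of Hodge structure are polarized and admit integral lattices.

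## 2. Geometric preparations

### 2.1. Standard variations

Let $V$ be a rational variation on $S_{\mathbb C}$ with Hodge types among $(1,-1),(0,0),(-1,1)$. Put $h=h(V)=\dim V^{-1,1}$, and let $d(V)$ be the generic rank of its period map.

Suppose that a totally real or CM field $E$ acts on $V$, and that the polarization is the trace of a symmetric, respectively hermitian, $E$-valued form. Let $F$ be the maximal totally real subfield of $E$, and put $N=\operatorname{rank}_EV$. Write $V_{\mathbb C}=\bigoplus_\sigma V_\sigma$, where $\sigma$ runs through the embeddings of $E$. For a real place $\tau$ of $F$, put $h_\tau=\sum_{\sigma\mid\tau}\dim V_\sigma^{-1,1}$.

**Definition 2.1.** The variation $V$ is *standard* if $h>0$ and the following hold.

* If $E=F$, then $h_\tau\le1$ for all $\tau$. If $E$ is CM, then for each $\sigma$ one of $V_\sigma^{1,-1}$ and $V_\sigma^{-1,1}$ vanishes.
* We have $\dim V_\sigma^{0,0}>N/2$ for all $\sigma$.
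* The connected algebraic monodromy group is $G=\operatorname{Res}_{F/\mathbb Q}\mathrm{SO}(V)$, respectively $\operatorname{Res}_{F/\mathbb Q}\mathrm{SU}(V)$.

The second condition gives $N\ge5$ in the orthogonal case. In the unitary case it gives $2h_\tau\le N-1$, and so $N\ge 3$. Thus $G$ is almost $\mathbb Q$-simple and acts $\mathbb Q$-irreducibly on $V$.

The next lemma follows Zarhin's determination of the Hodge groups of K3 surfaces.

**Lemma 2.2.** *Suppose that $E=F$ is the full Hodge endomorphism algebra of a very general fiber. If $N\ge5$, all $h_\tau\le1$, and $d(V)>0$, then $V$ is standard.*

*Proof.* Let $\mathfrak m\subset\operatorname{Lie}G$ be the generic Mumford–Tate algebra. The $V_\sigma$ are irreducible and pairwise non-isomorphic $\mathfrak m_{\mathbb C}$-modules. If $h_\sigma=1$, the image of $\mathfrak m_{\mathbb C}$ in $\mathfrak{so}(V_\sigma)$ is semisimple and contains $\operatorname{diag}(1,0,\dots,0,-1)$. By Kostant's theorem [Ka, Thm. 1.2], it is all of $\mathfrak{so}(V_\sigma)$. Galois conjugation gives the same conclusion for every $\sigma$.

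If $\mathfrak m\ne\operatorname{Lie}G$, Goursat's lemma shows that the projections for some $\sigma\ne\sigma'$ have the same kernel. After conjugating, we may assume $h_\sigma=1$. Then $V_{\sigma'}$ is the twist of $V_\sigma$ by an automorphism of $\mathfrak{so}(V_\sigma)$. The two are not isomorphic, so $N=8$ and $V_{\sigma'}$ is a half-spin representation. Its Hodge weights would be $\pm\frac12$, which is impossible.

The connected monodromy group is therefore normal in $G$ by [An, Thm. 1]. It is nontrivial since $d(V)>0$, so it equals $G$. ∎

### 2.2. Horizontal sections in the Hodge filtration

In §§2.2–2.3, $V$ is standard and $d(V)\ge h$. Call a tuple $\epsilon=(\epsilon_\sigma)$ with entries in $\{-1,0,1\}$ *balanced* if $\sum_\sigma\epsilon_\sigma=0$. Let $\check D=\prod_\tau\check D_\tau$ be the compact dual of the period domain for $G$.

**Lemma 2.3.** *Let $\epsilon$ be balanced, and choose nonzero vectors $\zeta_\sigma$ in a fiber of each $V_\sigma$. The locus $Y\subset\check D$ where $\zeta_\sigma\in\mathrm{Fil}^{\epsilon_\sigma}$ for all $\sigma$ is empty or has codimension at least $h$.*

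*Proof.* Assume that $Y=\prod Y_\tau$ is nonempty, and put $c=\max h_\tau$. It suffices to prove
$$\operatorname{codim}Y_\tau\ \ge\ h_\tau+c\sum_{\sigma\mid\tau}\epsilon_\sigma\tag{2.1}$$
and sum over $\tau$. If $h_\tau=0$, then $\epsilon_\sigma\le0$ for $\sigma\mid\tau$, and (2.1) is clear. So assume $h_\tau>0$.

In the orthogonal case, $c=1$ and $\check D_\tau$ is a quadric of dimension $N-2$. For $\epsilon_\tau=-1,0,1$, the codimension is $0,1,N-2$ respectively. This gives (2.1).

In the unitary case, put $a=h_\tau$ and choose $\sigma\mid\tau$ with $\dim V_\sigma^{1,-1}=a$. Then $\check D_\tau$ is the Grassmannian of $a$-planes $\Pi=\mathrm{Fil}^1V_\sigma$. We have $\mathrm{Fil}^0V_\sigma=V_\sigma$, $\mathrm{Fil}^0V_{\bar\sigma}=\Pi^\perp$ and $\mathrm{Fil}^1V_{\bar\sigma}=0$. The possibilities are as follows.

| $\epsilon_\sigma$ | $\epsilon_{\bar\sigma}$ | condition on $\Pi$ | codimension |
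|---|---|---|---|
| $\le0$ | $-1$ | none | $0$ |
| $\le0$ | $0$ | $\Pi\subset\zeta_{\bar\sigma}^\perp$ | $a$ |
| $1$ | $-1$ | $\zeta_\sigma\in\Pi$ | $N-a$ |
| $1$ | $0$ | $\zeta_\sigma\in\Pi\subset\zeta_{\bar\sigma}^\perp$ | $N-1$ |

Each row satisfies (2.1), because $a\le c$ and $2c\le N-1$. ∎

We use the Ax–Schanuel theorem [BT, Thm. 1.1] in the following form. Let $Y\subset\check D$ be a closed algebraic subset, and let $U$ be an irreducible component of its preimage in the universal cover of $S_{\mathbb C}$. If $\operatorname{codim}U<\operatorname{codim}Y$, then the Zariski closure of the image of $U$ in $S_{\mathbb C}$ has connected algebraic monodromy group strictly smaller than $G$. Monodromy is computed on the smooth locus.

Fix a Hodge-generic point $b\in S(\mathbb C)$ at which the period map has rank $d(V)$.

**Proposition 2.4.** *Let $\epsilon$ be balanced, and let $\zeta_\sigma$ be nonzero horizontal sections of the $V_\sigma$ near $b$. Every component through $b$ of the locus where $\zeta_\sigma\in\mathrm{Fil}^{\epsilon_\sigma}$ for all $\sigma$ has codimension at least $h$.*

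*Proof.* Suppose that a component $U$ has smaller codimension. By Lemma 2.3 and Ax–Schanuel, its Zariski closure $Z$ has connected monodromy group $H\subsetneq G$.

Since $Z$ contains $b$, it has the same generic Mumford–Tate group as $S_{\mathbb C}$. Hence $H$ is normal in $G$ by [An, Thm. 1], so $H=1$. By the theorem of the fixed part, $U$ lies in the fiber of the period map through $b$. That fiber has codimension $d(V)\ge h$ at $b$, a contradiction. ∎

**Corollary 2.5.** *Some fiber of $V$ contains a nonzero Hodge class.*

*Proof.* This is Green's perturbation argument. Choose a real vector $v\in V_b^{0,0}$ with all its components nonzero. By parallel transport it gives a section of the rank $h$ bundle $(V\otimes\mathcal O)/\mathrm{Fil}^0$. By Proposition 2.4, its restriction to a suitable $h$-dimensional ball has an isolated zero at $b$. An isolated holomorphic zero has positive degree, so the section attached to any nearby rational vector also has a zero. There that vector is a Hodge class. ∎

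### 2.3. Reduction modulo $p$

Suppose that the de Rham bundle of each $V_\sigma$ has been extended to a vector bundle $M_\sigma$ on $S$. We assume it carries an integrable connection relative to $B$ and a Hodge filtration by subbundles.

**Proposition 2.6.** *There is a dense open subscheme $S^\circ\subset S$ for which the following data do not exist:*

* *a map $B\to k$ to an algebraically closed field of characteristic $p$;*
* *a $k$-morphism $\gamma:\operatorname{Spec}k[[y_1,\dots,y_e]]\to S_k^\circ$ with $e>n-h$, whose differential has generic rank $e$;*
* *a balanced $\epsilon$, and for every $\sigma$ a nonzero horizontal section of $\gamma^*M_\sigma$ lying in $\mathrm{Fil}^{\epsilon_\sigma}$.*

*Proof.* Put $e_0=n-h+1$. Let $\mathbf P\to S$ be the fiber product of the bundles of lines in the $M_\sigma$.

If $r!$ is invertible, Taylor's formula extends a vector at a geometric point $s$ to the $r$-th infinitesimal neighborhood of $s$ in its fiber over $B$. For a geometric point $(s,([\zeta_\sigma]))$ of $\mathbf P[1/r!]$, consider the subscheme of this neighborhood where the extension of each $\zeta_\sigma$ lies in $\mathrm{Fil}^{\epsilon_\sigma}$. These subschemes are the fibers of a finite scheme over $\mathbf P[1/r!]$. The locus $Z_{r,\epsilon}$ where their length is at least $\binom{r+e_0}{r}$ is therefore closed.

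By Proposition 2.4 and the theory of the Hilbert–Samuel polynomial, $\bigcap_rZ_{r,\epsilon}$ misses the fiber $\mathbf P_b$. This fiber is noetherian. Hence there is an $r_0$ such that $\bigcap_{r\le r_0}Z_{r,\epsilon}$ misses it for every balanced $\epsilon$. Let $S^\circ$ be the complement in $S[1/r_0!]$ of the images of these finitely many closed sets. It is open because $\mathbf P\to S$ is proper, and it contains $b$.

Suppose that data as in the statement are given. Let $\kappa$ be an algebraic closure of $\operatorname{Frac}k[[y]]$. For $r\le r_0$, the substitution $y\mapsto y+\delta$ gives a morphism
$$\operatorname{Spec}\kappa[\delta_1,\dots,\delta_e]/(\delta)^{r+1}\longrightarrow S_\kappa^\circ .$$
It is a closed immersion, by the assumption on the differential. On it, each horizontal section is the Taylor extension of its nonzero value at $\delta=0$, and lies in $\mathrm{Fil}^{\epsilon_\sigma}$. The source has length $\binom{r+e}{r}\ge\binom{r+e_0}{r}$. So these values define a point of $\bigcap_{r\le r_0}Z_{r,\epsilon}$ over $S^\circ$, a contradiction. ∎

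### 2.4. Equations for a Frobenius-invariant section

Let $k$ be algebraically closed of characteristic $p>2$. Give $R=W[[x_1,\dots,x_n]]$ the Frobenius lift $\phi$ with $\phi(x_i)=x_i^p$. Let $M$ be a finite free $R$-module, and let $\mathrm{Fil}^0\subset M$ be a direct summand of corank $h\le n$. Let $\Phi:M\to p^{-1}M$ be $\phi$-linear with $\Phi(\mathrm{Fil}^0)\subset M$. Put $M_0=M/(x)M$.

**Proposition 2.7.** *Suppose that $\zeta\in M\otimes_RK[[x]]$ is fixed by $\Phi$ and that $\zeta(0)\in pM_0$. Then $\zeta$ converges on the open unit polydisc, and at least one of the following holds.*

1. *The value of $\zeta$ lies in $\mathrm{Fil}^0$ at some point of the polydisc defined over a finite extension of $K$.*
2. *There is a continuous $W$-algebra map $\tilde\gamma:R\to W[[y_1,\dots,y_e]]$, with $e>n-h$ and $\tilde\gamma(x_i)\in(y)$, whose Jacobian modulo $p$ has rank $e$ and for which $\tilde\gamma^*\zeta\in M\otimes_RW[[y]]$.*

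*Proof. Step 1: a series with controlled denominators.* Choose a basis $m_1,\dots,m_h$ of a complement to $\mathrm{Fil}^0$. For $g=(g_1,\dots,g_h)$ with entries in the maximal ideal of $R$, set
$$\mathcal L(g)=\sum_{j=1}^h\sum_{i\ge0}g_j^{p^i}\,\Phi^i(m_j).$$
Since $\Phi^i(m_j)\in p^{-i}M$, this converges on the open polydisc. Moreover,
$$(1-\Phi)\mathcal L(g)=\sum_jg_jm_j+\sum_j\sum_{i\ge1}\bigl(g_j^{p^i}-\phi(g_j)^{p^{i-1}}\bigr)\Phi^i(m_j)\ \in M,\tag{2.2}$$
because the $i$-th bracket is divisible by $p^i$.

*Step 2: we find $g$ and $z\in\mathrm{Fil}^0$ such that*
$$\zeta=z+\mathcal L(g).\tag{2.3}$$
First work modulo $(x)$, writing $g_j=pc_j$ with $c_j\in W$. We have $p^i-i\ge2$ for $i\ge1$. So $c\mapsto p^{-1}\mathcal L(pc)(0)$ is given by integral restricted power series and is congruent to $\sum c_jm_j$ modulo $p$. Hensel's lemma solves (2.3) modulo $(x)$.

Suppose that $\eta=\zeta-z-\mathcal L(g)$ vanishes modulo $(x)^r$, where $r\ge1$. By (2.2), $(1-\Phi)\eta\in M$. Since $\Phi\eta$ vanishes modulo $(x)^{pr}$, the degree $r$ term of $\eta$ is integral. Adding forms $g_j'$ of degree $r$ to the $g_j$ changes $\mathcal L(g)$, modulo $(x)^{r+1}$, by
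$$\sum_jg_j'\Bigl(m_j+\sum_{i\ge1}g_j(0)^{p^i-1}p^i\Phi^i(m_j)\Bigr).$$
The vectors in parentheses are congruent to the $m_j$ modulo $p$, so they still span a complement to $\mathrm{Fil}^0$. We can thus remove the degree $r$ term by integral changes of $g$ and $z$ of order $r$. Passing to the limit proves (2.3), and with it the convergence of $\zeta$.

*Step 3: the alternative.* If $(R/(g))[1/p]\ne0$, a maximal ideal of this ring gives a point at which $\zeta=z\in\mathrm{Fil}^0$. This is case 1.

Otherwise, choose a minimal prime $\mathfrak q$ over $(g)$. It contains $p$, and $Q=R/\mathfrak q$ has dimension $e\ge n+1-h\ge1$. The normalized blow-up of the closed point of $\operatorname{Spec}Q$ is regular at a general closed point of its exceptional divisor. Completing there gives a local injection $Q\to k[[y_1,\dots,y_e]]$ with $y_j\in\operatorname{Frac}Q$.

The $x_i$ generate $Q$ over $Q^p$. So each $dy_j$ is a combination of the $dx_i$ over the fraction field, and the Jacobian has rank $e$. Lift the images of the $x_i$ to series over $W$ without constant term. The resulting map $\tilde\gamma$ sends each $g_j$ into $pW[[y]]$, and (2.3) shows that $\tilde\gamma^*\zeta$ is integral. ∎

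## 3. Period morphisms

In this section, $V\subset R^2f_{\mathbb C*}\mathbb Q(1)$ is standard and $d(V)\ge h(V)$. We freely enlarge $B$ and replace $S$ by connected finite étale covers.

### 3.1. General set-up

Put $V'=V\oplus E^4$, where $E^4$ is constant of type $(0,0)$ with orthonormal basis $e_1,\dots,e_4$. Let $G'$ be the restriction of scalars of $\mathrm{SO}(V')$ or $\mathrm{SU}(V')$, with Lie algebra $\mathfrak g'$. By the first condition of Definition 2.1, $\mathfrak g'$ has Hodge types $(1,-1),(0,0),(-1,1)$. We obtain a $\mathbb Q$-simple adjoint Shimura datum of type $A$, $B$ or $D^{\mathbb R}$.

By [De, Prop. 2.3.10], this is the adjoint of a datum $(G_1,X_1)$ of Hodge type. Choose a neat level. After a finite étale cover, the period map of $V'$ lifts to the corresponding Shimura variety, and it is algebraic by Borel's theorem.

Let $\mathcal A$ be the pullback of the universal abelian scheme, and let $\mathbf H$ be its first cohomology. Then $\operatorname{End}(\mathbf H)$ contains the variation $\mathfrak g_1=\mathfrak z\oplus\mathfrak g'$, where $\mathfrak z$ is central. Elements of $\mathfrak g'$ supported on $E^4$ are constant Hodge classes, and hence rational endomorphisms of $\mathcal A$. For $j=2,3,4$, let $J_j$ send $e_1\mapsto e_j$ and $e_j\mapsto-e_1$, and vanish on the orthogonal complement of these two vectors.

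**Lemma 3.1.** *There is an isomorphism of variations*
$$V\simeq\{x\in\mathfrak g_1:[J_j,[J_j,x]]=-x\ \text{ for }j=2,3,4\}.\tag{3.1}$$
*Under it, $E$ acts by polynomials in commutators with rational endomorphisms of $\mathcal A$.*

*Proof.* The $j$-th equation says that $x$ lies in $\mathfrak g'$ and interchanges $Ee_1\oplus Ee_j$ with its orthogonal complement. The three equations together leave only the blocks between $Ee_1$ and $V$. So $x\mapsto x(e_1)$ is the required isomorphism.

An element $a\in F$ acts as $-\operatorname{ad}(aJ_2)\operatorname{ad}(J_2)$. A purely imaginary $\delta\in E$ acts as $-\operatorname{ad}(\operatorname{diag}(\delta,-\delta,0,0))$. ∎

At almost all primes the level is hyperspecial, and a fixed model of the Shimura variety agrees with Kisin's canonical model [Ki10]. After enlarging $B$, we may assume the following.

* The ring $B$ is smooth over $\mathbb Z[1/2\ell]$ and contains every conjugate of $\mathcal O_E$.
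* The period morphism extends from $S$ to the canonical model, and the endomorphisms above extend over $S$.
* The de Rham realization of (3.1) extends to $M=\bigoplus M_\sigma\subset\operatorname{End}(\mathbf H_{\rm dR})$. Each $M_\sigma$ is horizontal and is a direct summand as a filtered bundle.

The de Rham realization of $\mathfrak g_1$ is stable under crystalline Frobenius after inverting $p$ [Ki17, §1.3]. Thus (3.1) defines a lisse sheaf $\mathbf V_\ell$ on $S$, and in characteristic $p$ an $F$-isocrystal $\mathbf V_{\rm crys}$ with underlying connection $M[1/p]$. By Lemma 3.1, $E$ acts on both.

### 3.2. Matching $\ell$-adic realizations

**Proposition 3.2.** *After enlarging $B$, the inclusion of $V$ induces a morphism of lisse sheaves $\alpha:\mathbf V_\ell\to R^2f_*\mathbb Q_\ell(1)$ on $S$.*

*Proof.* The morphism $\alpha$ is already defined over $S_{\mathbb C}$. Corollary 2.5 gives a point $b_0$ and a nonzero Hodge class $v\in V_{b_0}$. This class comes both from a rational endomorphism of $\mathcal A_{b_0}$ and from a $\mathbb Q$-divisor on $\mathcal X_{b_0}$. Enlarge $B$ so that the point, the endomorphism and the divisor are defined over $k_0=\operatorname{Frac}B$.

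The point $b_0$ makes $\operatorname{Gal}_{k_0}$ act on both stalks. For $g$ in this group, $g\alpha g^{-1}-\alpha$ commutes with geometric monodromy and kills $v$. By irreducibility, the monodromy orbit of $v$ spans $V_{b_0}$. Hence $g\alpha g^{-1}=\alpha$. So $\alpha$ descends to $S_{k_0}$, and it extends over $S$ by normality. ∎

No comparison with the crystalline cohomology of $\mathcal X$ will be needed.

### 3.3. Special endomorphisms

Let $s\in S$ have positive characteristic. Let $\Lambda_s\subset\operatorname{End}(\mathcal A_{\bar s})_{\mathbb Q}$ consist of the elements whose realizations lie in $\mathbf V_\ell$ and $\mathbf V_{\rm crys}$. It is an $E$-vector space by Lemma 3.1.

**Proposition 3.3.** *The space $\Lambda_s$ spans the Tate classes in $\mathbf V_{\ell,\bar s}$.*

*Proof.* Suppose first that $k(s)$ is finite. Let $I$ be the $\mathbb Q$-group of self-quasi-isogenies of $\mathcal A_{\bar s}$ fixing the étale and crystalline tensors that define $G_1$. By [Ki17, Cor. 2.3.2], $I_{\mathbb Q_\ell}$ is the centralizer in $G_{1,\mathbb Q_\ell}$ of a sufficiently divisible power of Frobenius. So $\operatorname{Lie}I$ is a rational structure on the Tate classes of $\mathfrak g_{1,\ell}$, and its crystalline realization also lies in $\mathfrak g_1$. The equations (3.1) are $\mathbb Q$-linear conditions in $\operatorname{End}(\mathcal A_{\bar s})_{\mathbb Q}$, which gives the claim.

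In general, extend $k(s)$ finitely so that all geometric endomorphisms are defined over it. Spread them out over a smooth connected variety $Z\to S$ over a finite field, and choose a closed point $t\in Z$. By Zarhin's theorem [Za] and the first case, every Tate class in $\mathbf V_{\ell,\bar s}$ lies in
$$\bigl(\operatorname{End}(\mathcal A_{\bar s})_{\mathbb Q}\cap\Lambda_t\bigr)\otimes\mathbb Q_\ell,$$
where the intersection is taken in $\operatorname{End}(\mathcal A_{\bar t})_{\mathbb Q}$. A section of a lisse sheaf or isocrystal on $Z$ that vanishes at $t$ is zero. Applying this to the quotients $\operatorname{End}(\mathbf H)/\mathbf V$ shows that the intersection is contained in $\Lambda_s$. ∎

## 4. Proofs of theorems

### 4.1. A general statement

**Theorem 4.1.** *Suppose that, on a connected finite étale cover of $S_{\mathbb C}$,*
$$R^2f_*\mathbb Q(1)=V_0\oplus V_1\oplus\dots\oplus V_m,$$
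*where $V_0$ is constant of type $(0,0)$, and each $V_i$ with $i\ge1$ is standard with $d(V_i)\ge h(V_i)$.*

**(a)** *There is a dense open subscheme $S^\circ\subset S$ over which every fiber of positive characteristic satisfies the Tate conjecture for divisors.*

**(b)** *Suppose further that all $h(V_i)\le2$. Assume that, on the smooth locus of each irreducible divisor of $S_{\mathbb C}$, every class of $R^2f_*\mathbb Q(1)$ with finite monodromy orbit is a Hodge class. Then $S^\circ$ can be taken to be the preimage of a dense open subscheme of $\operatorname{Spec}B$.*

By Chevalley's theorem, both conclusions can be checked after enlarging $B$ and taking a finite étale cover. We may therefore apply §3 to every $V_i$ with $i\ge1$.

The summand $V_0$ is the span of the divisors on the geometric generic fiber. It thus defines a lisse subsheaf whose stalks are algebraic. By Proposition 3.2, the decomposition induces one of lisse sheaves on $S$. By Proposition 3.3, the Tate conjecture at $s$ follows if $\alpha(\zeta)$ is algebraic for each $V=V_i$ and each $\zeta\in\Lambda_s$.

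Let $S^\circ$ be the intersection of the open sets that Proposition 2.6 attaches to the $V_i$.

### 4.2. Lifting special endomorphisms

**Proposition 4.2.** *Let $s\in S$ have characteristic $p$, and put $k=\overline{k(s)}$ and $h=h(V)$. Suppose that $\zeta\in\Lambda_s$ and that $\alpha(\zeta)$ is not algebraic. Then $s\notin S^\circ$. Moreover, a nonzero multiple of $\zeta$ extends to an endomorphism of $\gamma^*\mathcal A$ for some*
$$\gamma:\operatorname{Spec}k[[y_1,\dots,y_e]]\to S_k$$
*centered at $\bar s$, whose differential has generic rank $e>n-h$.*

*Proof. Step 1: local coordinates.* Choose an injective lift $B\to W$ of $B\to k$. To see that one exists, note that the lifts form a polydisc because $B$ is smooth over $\mathbb Z$. Each nonzero element of $B$ vanishes on a closed nowhere dense subset, so Baire's theorem applies. Since $k$ is countable, we can also choose an isomorphism $\overline K\simeq\mathbb C$ over $B$.

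The completed local ring of $S_W$ at $\bar s$ is $R=W[[x_1,\dots,x_n]]$. We recall the shape of Frobenius for an abelian scheme over such a ring. After splitting the Hodge filtration, Frobenius on $\mathbf H_{\rm dR}$ is multiplication by $p$ on $\mathrm{Fil}^1$, followed by a semilinear map with invertible linearization. Write $\nu$ for the exponent of divisibility by $p$. For $x=x_{-1}+x_0+x_1$ in the induced grading of $\operatorname{End}(\mathbf H_{\rm dR})$, it follows that
$$\nu(\Phi x)=\min_i\bigl(\nu(x_i)+i\bigr).\tag{4.1}$$
As $M_R$ is saturated and $M_R[1/p]$ is $\Phi$-stable, $M_R$ satisfies the hypotheses of §2.4.

Multiply $\zeta$ by an integer so that it lies in $p\operatorname{End}(\mathcal A_{\bar s})$. Its crystalline realization extends to a horizontal section of $M\otimes K[[x]]$, which we still denote by $\zeta$. This section is fixed by $\Phi$, since $\Phi\zeta$ is horizontal and has the same constant term. Proposition 2.7 therefore applies.

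*Step 2: the first alternative is impossible.* The value of $\zeta$ at a point $\tilde s$ of the polydisc is the image of its crystalline realization under the Berthelot–Ogus isomorphism. Suppose that this value lies in $\mathrm{Fil}^0$. Then it preserves the Hodge filtration of $\mathcal A_{\tilde s}$, so $\zeta$ lifts to a rational endomorphism by [BO, Thm. 3.15].

View $\tilde s$ as a point of $S_{\mathbb C}$. The lifted endomorphism is a Hodge class. It lies in $V_{\tilde s}$ because its $\ell$-adic realization lies in $\mathbf V_\ell$. By the Lefschetz $(1,1)$-theorem, it is the class of a $\mathbb Q$-divisor on $\mathcal X_{\tilde s}$. This divisor specializes to the class $\alpha(\zeta)$, contrary to our assumption.

*Step 3: the second alternative forces $s\notin S^\circ$.* We now have $\tilde\gamma:R\to W[[y]]$ such that $\xi=\tilde\gamma^*\zeta$ is integral and horizontal. Let $\gamma$ be its reduction modulo $p$. Give $W[[y]]$ the Frobenius lift $y_j\mapsto y_j^p$, and write $\Phi$ for the resulting crystalline Frobenius. As in Step 1, $\Phi\xi=\xi$.

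Decompose $\xi=\sum\xi_\sigma$, regarding the $\sigma$ as embeddings $E\to K$. Since $\Phi$ commutes with $E$, we have $\Phi\xi_\sigma=\xi_{\phi\sigma}$.

Every $\xi_\sigma$ is nonzero. Indeed, the set of $\sigma$ with $\xi_\sigma(0)=0$ is $\phi$-stable. It therefore defines an idempotent of $E\otimes\mathbb Q_p$ that kills the crystalline realization of $\zeta$. But $E\zeta\otimes\mathbb Q_p$ is free of rank one over $E\otimes\mathbb Q_p$, and crystalline realization is injective on $\operatorname{End}(\mathcal A_{\bar s})\otimes\mathbb Q_p$. So the idempotent is zero.

Put $\nu_\sigma=\nu(\xi_\sigma)$ and $\epsilon_\sigma=\nu_{\phi\sigma}-\nu_\sigma$. Then $\sum\epsilon_\sigma=0$. The section $p^{-\nu_\sigma}\xi_\sigma$ has valuation $0$, and its image under $\Phi$ has valuation $\epsilon_\sigma$. By (4.1), we have $\epsilon_\sigma\in\{-1,0,1\}$, and
$$p^{-\nu_\sigma}\xi_\sigma\bmod p$$
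is a nonzero horizontal section of $\gamma^*M_\sigma$ lying in $\mathrm{Fil}^{\epsilon_\sigma}$. If $s$ were in $S^\circ$, then $\gamma$ would factor through $S_k^\circ$, contradicting Proposition 2.6.

*Step 4: extension along $\gamma$.* The section $\xi$ is an endomorphism of the Dieudonné crystal of $\gamma^*\mathcal A$. The Dieudonné functor is fully faithful over $\operatorname{Spf}k[[y]]$ [dJ, Main Thm. 1], so $\xi$ comes from an endomorphism of the $p$-divisible group. The Serre–Tate theorem and Grothendieck's existence theorem then extend $\zeta$ to $\gamma^*\mathcal A$. ∎

This proves Theorem 4.1(a).

### 4.3. The remaining fibers

*Proof of Theorem 4.1(b).* After enlarging $B$, we may assume that $S^\circ$ is dense in every fiber over $B$. We may also assume that the codimension one points of these fibers outside $S^\circ$ are generic points of fibers of finitely many relative divisors $Z_j$.

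Replace each $Z_j$ by a finite étale cover of a dense open subscheme, and enlarge $B$ again. We can arrange that $Z_j$ is smooth with geometrically connected fibers. By the hypothesis and the $(1,1)$-theorem, we can also arrange that the classes with finite monodromy orbit on $Z_{j,\mathbb C}$ are spanned by line bundles on $\mathcal X_{Z_j}$.

The geometric monodromy group of a lisse sheaf on the fibers of $Z_j$ is constant, up to conjugacy, over a dense open subset of $\operatorname{Spec}B$ [Ka, Thm. 8.18.2]. Restrict to such a subset. A Tate class at the generic point of a fiber of $Z_j$ has finite geometric monodromy orbit, so it lies in the span of those line bundles. Together with (a), this proves the Tate conjecture at every point of positive characteristic that has codimension at most one in its fiber.

Now suppose that some $\alpha(\zeta)$ with $\zeta\in\Lambda_s$ is not algebraic. Take $\gamma$ from Proposition 4.2, and let $s'\in S$ be the image of its generic point. The differential of $\gamma$ has rank at least $n-1$, so $s'$ has codimension at most one in its fiber.

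Endomorphisms of an abelian variety do not change under extension of algebraically closed fields. So the extension of $\zeta$ along $\gamma$ is generically defined over a finite extension of $k(s')$. Its image under $\alpha$ is then a Tate class at $s'$, and hence algebraic. Specializing along $\gamma$ shows that $\alpha(\zeta)$ is algebraic, a contradiction. ∎

### 4.4. Specializations to Theorems 1.1, 1.2 and 1.3

*Proof of Theorem 1.3.* Pass to a finite étale cover on which the algebraic monodromy group is connected. It then lies in the generic Mumford–Tate group. So each $T$, with its endomorphisms, extends to a variation. These variations are standard by Lemma 2.2, and Theorem 4.1(a) applies. ∎

*Proof of Theorem 1.2.* Let $B=\mathbb Z[\zeta_5,1/10\ell]$, and let $S\subset\mathbb A_B^6$ be the locus where (1.1) is smooth. We verify the hypotheses of Theorem 4.1(b).

We use Griffiths' description of the Kodaira–Spencer map by the Jacobian ring $\mathcal R$ of $P$, whose socle has degree $12$ [Vo, Ch. 6]. The group $D_5$ lies in $\mathrm{SL}_4$, so $H^{2,0}\simeq\mathcal R_1$ equivariantly. We have $\mathbb Q[D_5]\simeq\mathbb Q^2\times M_2(\mathbb Q(\sqrt5))$. Hence $R^2f_*\mathbb Q(1)$ is the sum of its $\mu$-invariant part, which has type $(0,0)$, and two copies of a variation $U$ with an action of $\mathbb Q(\sqrt5)$. We take $U$ to be the $\iota$-invariant copy. Then $U_{\mathbb R}=U_1\oplus U_2$, and the holomorphic forms in these two summands are spanned by
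$$\omega_1=x_1+x_4,\qquad\omega_2=x_2+x_3.$$

*The Kodaira–Spencer map of each $\omega_j$ has rank $4$ everywhere.* A tangent vector to $S$ is an invariant quintic $Q$, and its image is $\omega_jQ\in\mathcal R_6$. Suppose that $\omega_1Q=0$. Separating $\mu$-weights gives $x_1Q=x_4Q=0$.

The restrictions of the partial derivatives of $P$ to the line $x_1=x_4=0$ have no common zero. So $\mathcal R/(x_1,x_4)$ is a quotient of a complete intersection of two binary quartics, and it vanishes in degree $7$. Therefore $Q\mathcal R_7=0$, and $Q=0$ in $\mathcal R_5$ by Macaulay duality. The same argument applies to $\omega_2$.

The invariant quintics that vanish in $\mathcal R_5$ form the space $(\mathfrak{gl}_4)^{D_5}P$, which has dimension $2$. This proves the claim.

*The two real places are distinct.* The quadratic form $q_j(Q)=\langle\nabla_Q\omega_j,\nabla_Q\omega_j\rangle$ is a nonzero multiple of $\omega_j^2Q^2\in\mathcal R_{12}$. At the Fermat quintic, take
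$$Q=x_1x_4(c_3u+c_4v)+x_2x_3(c_5u+c_6v).$$
The coefficients of $(x_1x_2x_3x_4)^3$ in $\omega_1^2Q^2$ and $\omega_2^2Q^2$ are
$$4(2c_4c_6+c_5^2)\qquad\text{and}\qquad4(2c_3c_5+c_4^2).$$
So $q_1$ and $q_2$ are nonzero and not proportional.

*The summands are standard.* Pass to a cover with connected algebraic monodromy group. Let $T_j\subset U_j$ be the simple real subvariation containing $\omega_j$. All the other real constituents of $U$ have type $(0,0)$.

The division algebra $\operatorname{End}(T_j)$ acts faithfully on the line $\mathbb C\omega_j$, so it is $\mathbb R$ or $\mathbb C$. In the second case, $\omega_j$ and its derivatives would lie in an isotropic eigenspace, giving $q_j=0$. Hence $\operatorname{End}(T_j)=\mathbb R$, and the polarization of $T_j$ is unique up to scale. Since $q_1$ and $q_2$ are not proportional, $T_1\not\simeq T_2$.

Let $V$ be a simple rational summand of $U$ with $h(V)>0$. Then $V_{\mathbb R}$ contains some $T_j$ with multiplicity one, so $\operatorname{End}(V)\otimes\mathbb R$ has a factor $\mathbb R$. The division algebra $\operatorname{End}(V)$ is therefore a field with a real place. It carries a positive involution, so it is totally real.

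Each of its real eigenspaces is a simple constituent of $U_{\mathbb R}$, and so has $h_\tau\le1$. The Kodaira–Spencer computation gives $N=\operatorname{rank}T_j\ge6$ and $d(V)\ge4$, while $h(V)\le2$. By Lemma 2.2, $V$ is standard. The summands of type $(0,0)$ have finite monodromy, and so are constant on our cover.

*The condition on divisors.* Let $Z\subset S_{\mathbb C}$ be an irreducible divisor. The classes with finite monodromy orbit form a $D_5$-stable subvariation on its smooth locus. By the theorem of the fixed part, its Hodge filtration is horizontal. If it contained a nonzero holomorphic form, it would contain $\omega_1$ or $\omega_2$. The Kodaira–Spencer map of that form would then vanish on the five-dimensional tangent spaces of $Z$, whereas its kernel has dimension $2$. So the subvariation has type $(0,0)$.

Theorem 4.1(b) now applies, and a dense open subset of $\operatorname{Spec}B$ omits only finitely many primes. ∎

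*Proof of Theorem 1.1.* Let $X$ be the quintic. It contains the line $x_1+x_4=x_2+x_3=0$, and projection from this line extends to a morphism $X\to\mathbb P^1$. By (1.2), the generic fiber is the plane quartic
$$C:\ P_0w^4+P_2w^2+P_4=0.$$
It is regular of arithmetic genus $3$, and hence smooth for $p>7$ by Tate's theorem on genus change.

The involution $\iota$ acts on $C$ by $w\mapsto-w$, with four fixed points. The quotient therefore has genus one, and setting $Y=2P_0w^2+P_2$ gives its equation $Y^2=P_2^2-4P_0P_4$. Let $\mathcal E$ be its Jacobian.

The surface $X/\iota$ has only ordinary double points, and $\chi(\mathcal O_{X/\iota})=1+\dim H^0(K_X)^\iota=3$. Passing from a genus one fibration to its Jacobian preserves $\chi(\mathcal O)$ (see [LLR]), so $\mathcal E$ has height $3$.

By Theorem 1.2, $X$ satisfies the Tate conjecture. Hence the Tate–Shafarevich group of $\operatorname{Jac}(C)$ is finite, and so is that of its isogeny factor $\mathcal E$. The BSD conjecture for $\mathcal E$, including the leading term formula, follows from [KT]. ∎

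## References

[An] Y. André, *Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part*, Compositio Math. 82 (1992).

[ASD] M. Artin, H. P. F. Swinnerton-Dyer, *The Shafarevich–Tate conjecture for pencils of elliptic curves on K3 surfaces*, Invent. Math. 20 (1973).

[BO] P. Berthelot, A. Ogus, *F-isocrystals and de Rham cohomology I*, Invent. Math. 72 (1983).

[BT] B. Bakker, J. Tsimerman, *The Ax–Schanuel conjecture for variations of Hodge structures*, Invent. Math. 217 (2019).

[Ch] F. Charles, *The Tate conjecture for K3 surfaces over finite fields*, Invent. Math. 194 (2013).

[De] P. Deligne, *Variétés de Shimura*, Proc. Sympos. Pure Math. 33, Part 2 (1979).

[dJ] A. J. de Jong, *Crystalline Dieudonné module theory via formal and rigid geometry*, Publ. Math. IHÉS 82 (1995).

[GY] H. Guo, Z. Yang, *The Tate conjecture for surfaces of geometric genus one—embracing singularities*, preprint (2025).

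[HYZ] P. Hamacher, Z. Yang, X. Zhao, *On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics*, arXiv:2207.11904.

[Ka] N. Katz, *Exponential Sums and Differential Equations*, Ann. of Math. Studies 124 (1990).

[Ki10] M. Kisin, *Integral models for Shimura varieties of abelian type*, J. Amer. Math. Soc. 23 (2010).

[Ki17] M. Kisin, *Mod $p$ points on Shimura varieties of abelian type*, J. Amer. Math. Soc. 30 (2017).

[KT] K. Kato, F. Trihan, *On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$*, Invent. Math. 153 (2003).

[LLR] Q. Liu, D. Lorenzini, M. Raynaud, *Néron models, Lie algebras, and reduction of curves of genus one*, Invent. Math. 157 (2004).

[Ma] D. Maulik, *Supersingular K3 surfaces for large primes*, Duke Math. J. 163 (2014).

[Mo] B. Moonen, *On the Tate and Mumford–Tate conjectures in codimension 1 for varieties with $h^{2,0}=1$*, Duke Math. J. 166 (2017).

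[MP] K. Madapusi Pera, *The Tate conjecture for K3 surfaces in odd characteristic*, Invent. Math. 201 (2015).

[NO] N. Nygaard, A. Ogus, *Tate's conjecture for K3 surfaces of finite height*, Ann. of Math. 122 (1985).

[RS] S. Rams, M. Schütt, *The Barth quintic surface has Picard number 41*, arXiv:1107.2210.

[Ur] D. Urbanik, *Algebraic cycle loci at the integral level*, preprint (2022).

[UY] D. Urbanik, Z. Yang, *Special loci in the moduli of curves*, arXiv:2610.08382.

[Vo] C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge Univ. Press (2003).

[Za] Yu. Zarhin, *Endomorphisms of abelian varieties over fields of finite characteristic*, Math. USSR Izv. 9 (1975).
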